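\documentclass[11pt]{amsart}

\usepackage{amsthm,amssymb,amsfonts,amsmath}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Int}{int}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{problem}{Problem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Branched coverings in homotopy classes of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a $\pi_1$-surjective map between closed oriented smooth $n$-manifolds is homotopic to a branched covering as soon as its degree exceeds a constant that depends only on $n$. This extends to all dimensions results obtained by Edmonds in 1979 for surfaces and $3$-manifolds. The proof starts by treating a simplicial map as a vertex coloring and making this coloring proper through controlled subdivisions. As an application, a closed simply connected $4$-manifold, with any smooth structure, is quasiregularly elliptic if and only if $b_2^+\le 3$ and $b_2^-\le 3$.
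\end{abstract}

\maketitle

\section{Introduction}

Alexander \cite{Alexander} showed that every closed oriented PL $n$-manifold is a branched covering of the $n$-sphere. Allowing other targets and prescribing the homotopy class leads to the following problem: \emph{which maps $f\colon M\to N$ between closed connected oriented $n$-manifolds are homotopic to branched coverings?}

A map of positive degree lifts to a $\pi_1$-surjective map into a finite cover of $N$, so the $\pi_1$-surjective case is the essential one. Edmonds \cite{Edmonds2,Edmonds3} proved that a $\pi_1$-surjective map is homotopic to a branched covering if $n=2$ and $\deg f\ge 2$, and also if $n=3$ and $\deg f\ge 3$; see also \cite{BE-construction}. In higher dimensions the following results come closest.
\begin{itemize}
\item Walsh \cite{Walsh} proved that every such map is homotopic to an open map. The fibers of this map need not be finite.
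\item Piergallini \cite{Piergallini} represented every closed oriented PL $4$-manifold as a $4$-fold branched covering of $S^4$. Piergallini and Zuddas \cite{PZ} determined which $4$-manifolds are branched coverings of $\mathbb{CP}^2$, $S^2\times S^2$, and several other basic targets. See \cite{BPZ} for $4$-dimensional targets without $1$- and $3$-handles.
\item Berstein and Edmonds \cite{BE-degree} showed that a branched covering of $S^n$ by the torus $T^n$ has degree at least $n$. Any extension of Edmonds' theorems therefore needs a lower bound on the degree that grows with $n$.
\end{itemize}

To our knowledge, no such extension has been available for arbitrary targets in any dimension $n\ge 4$. Our main result provides one in all these dimensions.

\begin{theorem}\label{smooth-thm}
For every $n\ge 4$ there is an integer $k(n)$ with the following property. If $M$ and $N$ are closed connected oriented smooth $n$-manifolds, then every $\pi_1$-surjective map $f\colon M\to N$ of degree at least $k(n)$ is homotopic to a branched covering.
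\end{theorem}

\noindent The branched covering is PL with respect to smooth triangulations of $M$ and $N$. We do not determine the least possible value of $k(n)$.

Smoothness enters only through the existence of triangulations of bounded \emph{valence}, where the valence of a complex is the largest number of neighbors of a vertex. What we prove is the following combinatorial statement.

\begin{theorem}\label{PL-thm}
For all $n\ge 4$ and $\Delta\ge 1$ there is an integer $k(n,\Delta)$ with the following property. If closed connected oriented PL $n$-manifolds $M$ and $N$ have triangulations of valence at most $\Delta$, then every $\pi_1$-surjective map $f\colon M\to N$ of degree at least $k(n,\Delta)$ is homotopic to a branched covering.
\end{theorem}

Branched coverings by tori are a basic source of quasiregular maps. A closed oriented Riemannian $n$-manifold $N$ is \emph{quasiregularly elliptic} if there is a non-constant continuous map $F\colon\R^n\to N$ of class $W^{1,n}_{\mathrm{loc}}$ such that $\|DF\|^n\le K\det DF$ almost everywhere, for some constant $K$. Theorem \ref{smooth-thm} gives a homotopy-theoretic sufficient condition for this property.

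\begin{corollary}\label{torus-cor}
Let $N$ be a closed connected oriented smooth $n$-manifold, $n\ge 4$. Suppose that some map $T^n\to N$ has non-zero degree and is not injective on $\pi_1$. Then there is a branched covering $T^n\to N$, and $N$ is quasiregularly elliptic.
\end{corollary}

The results of Heikkil\"a and Pankka \cite{HP}, combined with those of \cite{PZ}, classify the simply connected quasiregularly elliptic $4$-manifolds up to homeomorphism. The maps in \cite{PZ} are built for the standard smooth structures. We show that the answer is the same for all exotic ones.

\begin{corollary}\label{four-cor}
A closed simply connected smooth $4$-manifold is quasiregularly elliptic if and only if $b_2^+\le 3$ and $b_2^-\le 3$.
\end{corollary}

Our starting point is the method of Izmestiev, Klee, and Novik \cite[Theorem 3.1]{IKN}, who make a vertex coloring proper by repeatedly subdividing a maximal ``dull'' face. A simplicial map $M\to N$ is a coloring of the vertices of $M$ by the vertices of $N$, and this coloring is proper exactly when the map has finite fibers. We adapt their method to such colorings. It keeps the valence bounded independently of the map, and so a large degree leaves many unbranched sheets to spare.

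The resulting map still reverses the orientation of some facets. A second coloring, whose colors are the spare sheets, lets us cancel these facets at the price of adding $1$-handles to $M$. We then remove the handles by modifying the branch set. As in \cite{IKN}, the sequence of moves is recorded by a cobordism. Ours ends up being a product, and this gives the homotopy.

Several other ingredients have classical sources. Canceling oppositely oriented sheets goes back to Hopf \cite{Hopf}, and performing surgery by changing the branch set of a double covering is the trick of Montesinos \cite{Montesinos}. Our use of transpositions in the monodromy is in the spirit of the theory for surfaces \cite{BE-construction,GK}.

Section 2 fixes terminology. In Section 3 we prove Theorem \ref{PL-thm} up to the addition of $1$-handles. Section 4 collects what we need about monodromy and surgery, and Section 5 contains the proofs of the results stated above. Some questions that remain are listed in Section 6.

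\section{Background and definitions -- part I}

We use standard PL topology as presented in \cite{Hudson,RS}. All complexes are finite. Unless stated otherwise, $M$, $M'$, and $N$ are closed connected oriented PL manifolds of dimension $n\ge 4$.

\subsection{Triangulations and subdivisions}

We write $\lk_L(F)$ for the link of a face $F$ in a complex $L$, $\partial F$ for the boundary complex of $F$, and $*$ for the join. In a complex of valence at most $\Delta$, every point lies in at most $2^\Delta$ closed simplices.

\begin{theorem}[Whitney {\cite[Chapter IV]{Whitney}}; see also \cite{BKW}]\label{whitney}
For every $n$ there is a number $\Delta_n$ such that every closed smooth $n$-manifold has a smooth triangulation of valence at most $\Delta_n$.
\end{theorem}

\noindent Indeed, Whitney's triangulation of a submanifold of $\R^{2n+1}$ is isomorphic to a subcomplex of the barycentric subdivision of one fixed periodic triangulation of $\R^{2n+1}$.

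\begin{lemma}\label{edgewise}
An $n$-dimensional complex of valence at most $\Delta$ has arbitrarily fine subdivisions of valence at most $2^{n+1+\Delta}$.
\end{lemma}

\begin{proof}
Order the vertices and take edgewise subdivisions \cite{EG}. Their mesh tends to zero, and a vertex has fewer than $2^{n+1}$ neighbors in each original simplex that contains it.
\end{proof}

\begin{theorem}[Zeeman \cite{Zeeman}]\label{zeeman}
Let $K$ be a subcomplex of $L$, and let $Y$ be a complex. If a simplicial map $K\to Y$ extends continuously over $L$, then it extends to a simplicial map on some subdivision of $L$ that contains $K$ as a subcomplex.
\end{theorem}

\subsection{Non-degenerate maps and branched coverings}

A PL map is \emph{non-degenerate} if its fibers are finite. For a simplicial map this means that adjacent vertices have distinct images.

Let $f\colon M\to N$ be non-degenerate, and choose triangulations that make it simplicial. Every subdivision of $N$ lifts to a subdivision of $M$ for which $f$ is again simplicial. The preimage of the open star of a vertex $y$ is the disjoint union of the open stars of the vertices in $f^{-1}(y)$.

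A facet of $M$ is \emph{positive} if $f$ preserves its orientation, and \emph{negative} otherwise. The map $f$ is a \emph{branched covering} if all facets are positive. In this case $f$ is a local homeomorphism outside the $(n-2)$-skeleton.

The \emph{local degree} $\deg_x f$ at $x\in M$ is the degree of $f\colon (U,U\setminus x)\to (N,N\setminus f(x))$, where $U$ is a small neighborhood of $x$. If $x$ is a vertex, it is the signed number of facets that contain $x$ and lie over any given facet containing $f(x)$. For every $y\in N$,
\begin{equation}\label{degree-sum}
\sum_{x\in f^{-1}(y)}\deg_x f=\deg f .
\end{equation}

We call $x$ \emph{good} if $f$ is an orientation-preserving local homeomorphism at $x$. The star of a good vertex is mapped isomorphically onto the star of its image, and all points of its open star are good.

\subsection{Tubings}

\begin{definition}
A map $p\colon M'\to N$ is a \emph{$t$-tubing} of a map $f\colon M\to N$ if there exist
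\begin{enumerate}
\item an oriented cobordism $W$ from $M$ to $M'$, obtained from $M\times[0,1]$ by successively attaching $t$ handles of index $1$ to the upper boundary, and
\item a map $W\to N$ that restricts to $f$ on $M$ and to $p$ on $M'$.
\end{enumerate}
A \emph{tubing} is a $t$-tubing for some $t\ge 0$.
\end{definition}

A tubing of $f$ has the same degree as $f$, and a map homotopic to a $t$-tubing is a $t$-tubing. A tubing of a tubing of $f$ is a tubing of $f$. A $0$-tubing of $f$ is homotopic to $f$ once $M'$ is identified with $M$ by a suitable orientation-preserving PL homeomorphism.

\section{A first step: branched coverings up to $1$-handles}

Here we show that every map of large degree has a tubing that is a branched covering. The fundamental group plays no role yet.

\subsection{Making colorings proper through subdivisions}

The next theorem adapts \cite[Theorem 3.1]{IKN}, where the target is a simplex, and adds a bound on the valence. We keep the word ``dull'' from there. The condition we attach to it is the one used in homological stability arguments, for instance in \cite[Section 2]{GRW}.

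\begin{theorem}\label{proper}
Let $Y$ be a combinatorial $d$-manifold without boundary, not necessarily connected, and let $L$ be a complex of dimension at most $d$. Let $\kappa\colon L\to Y$ be a simplicial map that is non-degenerate on a subcomplex $K$. Then there are a subdivision $L'$ of $L$ and a non-degenerate simplicial map $\kappa'\colon L'\to Y$ such that
\begin{enumerate}
\item $K$ is a subcomplex of $L'$, and $\kappa'$ agrees with $\kappa$ on $K$;
\item $\kappa'$ is homotopic to $\kappa$;
\item if $L$ and $Y$ have valence at most $\Delta$, then the valence of $L'$ is bounded by a number that depends only on $d$ and $\Delta$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on $d$; for $d=0$ there is nothing to do. Refer to $\kappa(v)$ as the color of $v$. Call a non-empty face \emph{dull} if each of its colors occurs in it at least twice. The map $\kappa$ is non-degenerate if and only if there are no dull faces. No face of $K$ contains a dull face.

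Let $F$ be a dull face of the largest size. No vertex $v$ of $\lk_L(F)$ has its color in $\kappa(F)$, since $F\cup\{v\}$ would be dull. No edge $e$ of $\lk_L(F)$ is monochromatic, since $F\cup e$ would be dull. Thus $\kappa$ restricts to a non-degenerate map
\begin{equation}\label{link-map}
\lk_L(F)\to \lk_Y(\kappa(F)).
\end{equation}
Its target is a combinatorial sphere of dimension $d'=d-|\kappa(F)|$. Since $1\le|\kappa(F)|\le |F|-1$, we have $0\le d'<d$ and $\dim\lk_L(F)\le d-|F|\le d'-1$. Hence \eqref{link-map} extends continuously over the cone on $\lk_L(F)$, and this cone has dimension at most $d'$. By Theorem \ref{zeeman} and the inductive hypothesis, \eqref{link-map} extends to a non-degenerate simplicial map
\[
C\to\lk_Y(\kappa(F)),
\]
where $C$ is a subdivision of the cone that contains $\lk_L(F)$ as a subcomplex.

Replace the star of $F$ by $\partial F*C$. This refines the stellar subdivision at $F$, and it affects only the faces that contain $F$. The colors on $C$ define a simplicial map from the new complex to $Y$. The old and the new map differ only on the star of $F$, agree on $\partial F*\lk_L(F)$, and send this star into the contractible star of $\kappa(F)$. They are therefore homotopic. Every new face contains a vertex of $C$, and the color of such a vertex occurs in that face only once. So $F$ has disappeared and no dull face has been created.

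Two distinct dull faces of the largest size do not lie in a common face, because their union would be dull. We can therefore treat all of them simultaneously, in one round. After at most $d$ rounds no dull faces are left. This proves (1) and (2).

For (3), note that under a given bound on the valences there are only finitely many isomorphism types of maps \eqref{link-map}. Fix one extension for each type. Then a round places a bounded number of new vertices in each simplex, so the valence after the round is bounded in terms of $d$ and the valences before it. As there are at most $d$ rounds, (3) follows.
\end{proof}

The following notion records the part of this bound that survives our later moves.

\begin{definition}
A \emph{folded map} is a non-degenerate PL map $f\colon M\to N$ together with a finite, possibly empty, family of PL $n$-balls $\sigma_i\subset M$, called \emph{negative balls}, such that
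\begin{enumerate}
\item the $\sigma_i$ have disjoint interiors, and their union is the union of the negative facets;
\item $f$ is injective on each $\sigma_i$.
\end{enumerate}
Its \emph{weight} is the maximum over $x\in M$ of
\[
\deg_x f+(n+1)\cdot\#\{i\mid x\in\sigma_i\}.
\]
\end{definition}

A folded map without negative balls is a branched covering.

\begin{corollary}\label{bounded-weight}
There is a positive integer $w=w(n,\Delta)$ such that, whenever $M$ and $N$ have triangulations of valence at most $\Delta$, every map $M\to N$ is homotopic to a folded map of weight at most $w$.
\end{corollary}

\begin{proof}
By Lemma \ref{edgewise}, the map has a simplicial approximation on a subdivision of $M$ of valence at most $2^{n+1+\Delta}$. By Theorem \ref{proper}, it is homotopic to a non-degenerate simplicial map on a subdivision of valence at most some $c=c(n,\Delta)$. Take the negative facets as the negative balls. The local degree at a point is at most the number of positive facets containing it, so the weight is at most $(n+1)2^c$.
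\end{proof}

\subsection{Shifting sheets}

For a simplicial map, all preimages of a vertex may fail to be good. We correct this by moving the sheets independently, using the conical shifts familiar from proofs of PL general position.

\begin{lemma}\label{shift}
Let $f\colon M\to N$ be a folded map of degree $k$ and weight at most $w$, where $w\ge 1$. Then $f$ is homotopic to a folded map with the same negative balls and the same local degrees, for which every point of $N$ has at least $k-nw$ good preimages.
\end{lemma}

\begin{proof}
Triangulate so that $f$ is simplicial and the negative balls are subcomplexes. Let $Z\subset N$ be the set of points with fewer than $k-nw$ good preimages. The number of good preimages is lower semicontinuous and constant on open simplices, so $Z$ is a subcomplex. It suffices to lower the dimension of $Z$ when $Z\neq\emptyset$.

Pass to the barycentric subdivisions. Let $y$ be the barycenter of a top-dimensional face of $Z$, and let $B$ be its closed star. Let $x_1,\dots,x_m$ be the preimages of $y$, and let $U_1,\dots,U_m$ be their open stars. Denote by $P\subset B$ the cone with apex $y$ over the $(n-2)$-skeleton of $\partial B$. A point of $\Int B\setminus P$ lies in the interior of a facet, so it has at least $\deg_{x_i}f$ good preimages in $U_i$.

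Fix a PL homeomorphism from $\partial B$ to the boundary of a Euclidean $n$-simplex $T$. For $z\in\Int T$, let $\varphi_z\colon B\to T$ be its conical extension with $\varphi_z(y)=z$. Then $\varphi_z(P)$ is a union of cones with apex $z$ over finitely many simplices $A\subset\partial T$. These simplices have dimension at most $n-2$ and do not depend on $z$. If a point $u\in\Int T$ lies in the cone over $A$, then $z$ lies in the affine span of $A\cup\{u\}$, which has dimension at most $n-1$. Consequently, the $(n+1)$-tuples of points $z$ whose sets $\varphi_z(P)$ have a common point in $\Int T$ form a semialgebraic set of dimension at most
\[
n+(n+1)(n-1)<(n+1)n.
\]
We can thus choose $z_1,\dots,z_m$ so that no point of $\Int T$ lies in more than $n$ of the sets $\varphi_{z_i}(P)$.

Put $h_i=\varphi_{z_1}^{-1}\circ\varphi_{z_i}$ on $B$, and extend it by the identity to a PL homeomorphism of $N$. It is isotopic to the identity by an isotopy fixed outside $\Int B$. Replace $f$ by $h_i\circ f$ on $U_i$, for each $i$. A point of $\Int B$ lies in $h_i(P)$ for at most $n$ indices $i$, and $\deg_{x_i}f\le w$ for all $i$. By \eqref{degree-sum}, this point now has at least $k-nw$ good preimages.

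The open stars of the barycenters $y$ are pairwise disjoint, so we can do this for all of them at once. Call the resulting map $f'$. It is non-degenerate and homotopic to $f$, and it reverses orientation in the same region as $f$.

Local degrees do not change. On $U_i$ this is clear. If $x$ lies in none of the sets $U_i$, then the fiber over $f(x)$ stays the same during the homotopy, and so does the local degree at $x$.

Next, let $S$ be a subcomplex of $M$ on which $f$ is injective. It contains at most one vertex over each $y$, so it meets at most one of the sets $U_i$ over each $B$. Hence $f'|_S=h\circ f|_S$ for an orientation-preserving homeomorphism $h$ of $N$. Taking for $S$ a negative ball shows that $f'$ is a folded map. If $x$ is good for $f$, then $f$ is injective on the union $S$ of the facets containing $x$. So good points remain good.

It follows that the set $Z$ for $f'$ is contained in the set $Z$ for $f$ and misses the interiors of its top-dimensional faces.
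\end{proof}

\subsection{Canceling a negative ball}

Let $f\colon M\to N$ be non-degenerate. Suppose that $c,c'\subset M$ are disjoint PL $n$-balls that $f$ maps homeomorphically onto the same ball of $N$, with opposite orientations. Remove their interiors, and identify each point of $\partial c$ with the point of $\partial c'$ that has the same image. We obtain a closed connected oriented PL manifold $M^*$ and a non-degenerate map $f^*\colon M^*\to N$. We say that $f^*$ arises by \emph{canceling} $c$ against $c'$.

The map $f^*$ is a $1$-tubing of $f$. To see this, attach the handle $c\times[0,1]$ to the top of $M\times[0,1]$ along $c$ and $c'$, and map it to $N$ by $(x,s)\mapsto f(x)$. Collapsing the tube $\partial c\times[0,1]$ to $\partial c$ gives a map from the upper boundary to $M^*$, and this map is homotopic to a PL homeomorphism.

A negative ball need not have a partner against which it can be canceled. We therefore cut it into small cells and color these cells by sheets.

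\begin{lemma}\label{cancel}
Let $f\colon M\to N$ be a folded map with $r\ge 1$ negative balls and weight at most $w$. Suppose that every point of $N$ has at least $2^{n+1}$ good preimages. Then some tubing of $f$ is a folded map with $r-1$ negative balls and weight at most $w$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a negative ball. Triangulate so that $f$ is simplicial and all negative balls are subcomplexes, and pass to the barycentric subdivisions. Order the vertices of $\sigma$ by increasing dimension of the faces whose barycenters they are. Each vertex then has at most $2^{n+1}-2$ earlier neighbors in $\sigma$.

Following this order, assign to each vertex $v$ of $\sigma$ a good vertex $v'$ with $f(v')=f(v)$, so that
\begin{equation}\label{sheet-coloring}
u' \text{ and } v' \text{ are not adjacent whenever } u \text{ and } v \text{ are adjacent in } \sigma.
\end{equation}
This is possible. For an earlier neighbor $u$ of $v$, the good vertex $u'$ is adjacent to exactly one vertex over $f(v)$, so fewer than $2^{n+1}$ choices of $v'$ are excluded.

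Let $c_v$ be the dual cell of $v$ in $\sigma$, that is, the closed star of $v$ in one more barycentric subdivision of $\sigma$. The cells $c_v$ are PL $n$-balls with disjoint interiors. They cover $\sigma$, and each point lies in at most $n+1$ of them. Two cells $c_u$ and $c_v$ meet only if $u$ and $v$ are adjacent in $\sigma$. Let $c'_v$ be the lift of $f(c_v)$ to the open star of $v'$.

All points of $c'_v$ are good, so $c'_v$ misses every negative ball. Moreover, the balls $c'_v$ are pairwise disjoint. Indeed, suppose that $c'_u$ meets $c'_v$, where $u\ne v$. As $f$ is injective on $\sigma$, the cell $c_u$ meets $c_v$, so $u$ and $v$ are adjacent in $\sigma$. The open stars of the distinct vertices $u'$ and $v'$ also meet, so $u'$ and $v'$ are adjacent. This contradicts \eqref{sheet-coloring}.

Now cancel $c_v$ against $c'_v$ for one vertex $v$ after another. Each step removes the interiors of these two balls and glues each point of $\partial c'_v$ to a single point of $\sigma$. It therefore leaves the remaining cells, their partners, and the other negative balls embedded, and it creates no intersections among them. So every step is defined. The final map $f^*\colon M^*\to N$ is a tubing of $f$, and it is a folded map whose negative balls are those of $f$ other than $\sigma$.

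It remains to bound the weight. Each point of $M^*$ is represented by a unique point $x\in M\setminus\bigcup_v c'_v$. If $x\notin\sigma$, nothing has changed near $x$. If $x\in\sigma$ lies in $j$ of the cells $c_v$, then $x$ has been identified with $j$ good points, each of local degree $1$. The facets removed around these $j+1$ points come in pairs with equal images and opposite signs. Hence the new local degree is $\deg_x f+j\le\deg_x f+n+1$. At the same time, the number of negative balls containing $x$ has dropped by one. Thus the weight has not increased.
\end{proof}

\begin{theorem}\label{up-to-handles}
Suppose that $M$ and $N$ have triangulations of valence at most $\Delta$, and set
\[
k(n,\Delta)=n\cdot w(n,\Delta)+2^{n+1}.
\]
Then every map $f\colon M\to N$ of degree at least $k(n,\Delta)$ has a tubing that is a branched covering, and for which every point of $N$ has a good preimage.
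\end{theorem}

\begin{proof}
Start with the folded map from Corollary \ref{bounded-weight}. Apply Lemmas \ref{shift} and \ref{cancel} alternately until no negative balls are left. The degree never changes and the weight stays at most $w(n,\Delta)$, so the first lemma always supplies the hypothesis of the second. Finish with one more application of Lemma \ref{shift}.
\end{proof}

\section{Background and definitions -- part II}

Throughout this section $p\colon M'\to N$ is a branched covering of degree $k\ge 3$.

\subsection{Lassos and monodromy}

The \emph{branch set} $\Sigma\subset N$ consists of the points that have a preimage which is not good. It is a subpolyhedron of dimension at most $n-2$, and $p$ is a $k$-sheeted covering over its complement. Fix a base point $y_0\notin\Sigma$ with preimages $x_1,\dots,x_k$, and put $G=\pi_1(N\setminus\Sigma,y_0)$. The \emph{monodromy} is the right action of $G$ on $\{1,\dots,k\}$ for which the lift of $u\in G$ starting at $x_i$ ends at $x_{i\cdot u}$. A branched covering is determined by its branch set and monodromy, up to a PL homeomorphism over the base \cite{Fox}.

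Let $b$ be an interior point of an $(n-2)$-simplex of $\Sigma$. A \emph{lasso} around $b$ is a loop in $N\setminus\Sigma$ that follows a path from $y_0$ to the boundary of a small disk transverse to $\Sigma$ at $b$, goes once around that boundary, and returns along the same path. By general position, the classes of lassos generate the kernel of $G\to\pi_1(N)$.

A point $b\in\Sigma$ is \emph{simple} if $\Sigma$ is a locally flat $(n-2)$-manifold near $b$ and the monodromy around it is a transposition. A lasso around a simple point is also called simple.

\begin{definition}
The branched covering $p$ is \emph{flexible} if
\begin{enumerate}
\item every point of $N$ has a good preimage, and
\item for $i=2,\dots,k$ there is a simple lasso $\mu_i$ with monodromy $(1\ i)$.
\end{enumerate}
\end{definition}

\subsection{Grafting}

Let $q\colon S^n\to S^n$ be the double covering branched along an unknotted $(n-2)$-sphere $\Sigma_0$. Let $B\subset N$ and $B_0\subset S^n$ be PL $n$-balls, and let $V$ be a union of components of $p^{-1}(B)$. Suppose that $p\colon V\to B$ is PL isomorphic to $q\colon q^{-1}(B_0)\to B_0$, and use an isomorphism to identify these two maps.

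Let $B_1=S^n\setminus\Int B_0$ be the complementary ball, and identify it with $B$ by a PL homeomorphism that is the identity on their common boundary. Replace $V\subset M'$ by $V_1=q^{-1}(B_1)$, and map $V_1$ to $B$ by $q$. We call the resulting map a \emph{graft} of $p$. It has no folds, so it is again a branched covering of degree $k$.

The old and the new manifold are the ends of a cobordism, the \emph{trace} of the graft. It is obtained by attaching the ball $D^{n+1}$ to the top of $M'\times[0,1]$ along $V\subset S^n=\partial D^{n+1}$. The sphere $V\cup V_1$ is mapped into the contractible set $B$, so the two branched coverings extend to a map from the trace to $N$.

We use two kinds of grafts.

\smallskip\noindent\textbf{Grafts of index 1.} Let $B$ be disjoint from $\Sigma$, let $V$ consist of two sheets over $B$, and let $B_0$ be disjoint from $\Sigma_0$. Then $D^{n+1}$ is attached as a $1$-handle, and the graft is a $1$-tubing of $p$. The branch set acquires a sphere of simple points whose monodromy exchanges the two sheets.

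\smallskip\noindent\textbf{Grafts of index 2.} Let $\gamma\subset N$ be a PL arc that meets $\Sigma$ exactly in its endpoints, both of which are simple. Suppose that $p^{-1}(\gamma)$ contains a circle $C$. This means that the same two lifts of $\gamma$ come together over both endpoints. We call $\gamma$ a \emph{matching arc} and $C$ its \emph{cycle}.

Let $B$ be a small regular neighborhood of $\gamma$, compatible with $\Sigma$, and let $V$ be the component of $p^{-1}(B)$ that contains $C$. Then $V$ is a regular neighborhood of $C$, and $V\to B$ is the double covering branched along the two disks $B\cap\Sigma$. The pair $(B,B\cap\Sigma)$ consists of two unknotted ball pairs of codimension $2$, joined by a $1$-handle that misses the two disks. This description determines the pair up to PL homeomorphism. We can therefore take for $B_0$ the corresponding neighborhood of any arc $\gamma_0\subset S^n$ that meets $\Sigma_0$ exactly in its endpoints.

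The set $q^{-1}(B_0)$ is a regular neighborhood of the circle $q^{-1}(\gamma_0)$, which is unknotted in $S^n$ because $n\ge 4$. Hence $D^{n+1}$ is attached as a $2$-handle. Its attaching circle generates $\pi_1(V)$, so it is freely homotopic to $C$ when suitably oriented.

\smallskip
In both cases the other $k-2$ sheets over $B$ are untouched and consist of good points. So both kinds of grafts preserve condition (1) in the definition of flexibility.

\begin{lemma}\label{make-flexible}
If every point of $N$ has a good preimage under $p$, then some tubing of $p$ is a flexible branched covering.
\end{lemma}

\begin{proof}
Take a ball around $y_0$ that misses $\Sigma$, and choose disjoint smaller balls $B_2,\dots,B_k$ in its interior, away from $y_0$. Over $B_i$ perform a graft of index $1$ on the sheets containing $x_1$ and $x_i$. For $\mu_i$ take a lasso around the new branch sphere in $B_i$ that stays in the large ball and avoids the other $B_j$.
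\end{proof}

\section{Removing the handles}

We first deduce Theorems \ref{smooth-thm} and \ref{PL-thm} from the proposition below. The two subsections after that prove the proposition, and the last one treats the corollaries.

\begin{proposition}\label{remove}
Let $f\colon M\to N$ be $\pi_1$-surjective, of degree at least $3$, and let $t\ge 1$. If some $t$-tubing of $f$ is a flexible branched covering, then so is some $(t-1)$-tubing of $f$.
\end{proposition}

\subsection{Proof of Theorems \ref{smooth-thm} and \ref{PL-thm}}

Let $k(n,\Delta)$ be the number from Theorem \ref{up-to-handles}, and let $f$ be as in Theorem \ref{PL-thm}.
\begin{enumerate}
\item By Theorem \ref{up-to-handles} and Lemma \ref{make-flexible}, some $t$-tubing of $f$ is a flexible branched covering.
\item Applying Proposition \ref{remove} $t$ times gives a $0$-tubing of $f$ that is a branched covering.
\item The cobordism of a $0$-tubing is $M\times[0,1]$. Its map to $N$ is a homotopy from $f$ to a branched covering.
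\end{enumerate}
This proves Theorem \ref{PL-thm}. By Theorem \ref{whitney}, Theorem \ref{smooth-thm} follows with $k(n)=k(n,\Delta_n)$. \qed

\subsection{Representing loops by matching arcs}

\begin{lemma}\label{matching}
Let $p\colon M'\to N$ be a flexible branched covering of degree $k\ge 3$. Then every element $a$ of the kernel of $p_*\colon\pi_1(M',x_1)\to\pi_1(N,y_0)$ is freely homotopic to the cycle of a matching arc. The arc can be chosen so that the graft along it is again flexible.
\end{lemma}

\begin{proof}
Let $\beta_1$ be the constant path at $x_1$. For $i\ge 2$, let $\beta_i$ be the lift of $\mu_i$ from $x_1$ to $x_i$. Given $u\in G$, let $\tilde u_i$ be its lift starting at $x_i$, and define the \emph{entries} of $u$ as the classes
\[
u[i]=\beta_i\,\tilde u_i\,\beta_{i\cdot u}^{-1}\in\pi_1(M',x_1),\qquad i=1,\dots,k.
\]
They satisfy
\begin{equation}\label{cocycle}
(uv)[i]=u[i]\;v[i\cdot u].
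\end{equation}

All entries of $\mu_i$ are trivial. For $\mu_i[1]$ this is the definition of $\beta_i$. The entry $\mu_i[i]$ is represented by a lift of $\mu_i^2$, and each remaining entry is conjugate to a closed lift of $\mu_i$. Each of these lifts contracts across a component of the preimage of the small disk of $\mu_i$.

Let $H\subset G$ be the subgroup generated by $\mu_2,\dots,\mu_k$. It realizes all permutations of $\{1,\dots,k\}$, and by \eqref{cocycle} all entries of its elements are trivial. Let $G_0\subset G$ be the kernel of the monodromy. By \eqref{cocycle}, each map $u\mapsto u[i]$ is a homomorphism on $G_0$. Hence
\[
\Pi=\{u[1]\mid u\in G_0,\ u[2]=1\}
\]
is a subgroup of $\pi_1(M',x_1)$. We show in three steps that $a\in\Pi$.

First, if $u\in G$ has a trivial entry $u[j]$, then all entries of $u$ lie in $\Pi$. Indeed, let $i\ne j$. Choose $h\in H$ with $1\cdot h=i$ and $2\cdot h=j$, and then choose $h'\in H$ with $huh'\in G_0$. By \eqref{cocycle}, $(huh')[1]=u[i]$ and $(huh')[2]=u[j]=1$.

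Second, every lasso has a trivial entry. The point that it encircles has a good preimage, and the lift of the lasso that encircles this preimage is closed and null-homotopic. So all entries of all lassos lie in $\Pi$. By \eqref{cocycle}, the same is true for every element of the kernel of $G\to\pi_1(N)$.

Third, by general position, $a$ is represented by a loop that misses $p^{-1}(\Sigma)$. The projection of this loop lies in the kernel of $G\to\pi_1(N)$, and its first entry is $a$. Thus $a\in\Pi$.

Choose $u\in G_0$ with $u[1]=a$ and $u[2]=1$. Then $\mu=\mu_2$ and $\mu'=u\mu u^{-1}$ are simple lassos with monodromy $(1\ 2)$, and \eqref{cocycle} gives
\[
(\mu'\mu^{-1})[1]=u[1]\,u[2]^{-1}=a.
\]
Slide $\mu$ and $\mu'$ slightly along $\Sigma$, so that they encircle distinct simple points $b$ and $b'$ that are not encircled by the original lassos $\mu_2,\dots,\mu_k$. Prolong their paths radially to paths $\alpha$ and $\alpha'$ from $y_0$ to $b$ and $b'$.

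The lifts of $\alpha$ from $x_1$ and $x_2$ have a common endpoint, and so do the lifts of $\alpha'$. The two lifts of $\alpha^{-1}\alpha'$ through $x_1$ and $x_2$ therefore form a loop. This loop is homotopic to the lift of $\mu'\mu^{-1}$ at $x_1$, so it represents $a$.

Since $n\ge 4$, a small homotopy in $N\setminus\Sigma$, fixed near $b$ and $b'$, turns $\alpha^{-1}\alpha'$ into an embedded arc $\gamma$ that misses the original lassos $\mu_2,\dots,\mu_k$ and their small disks. This homotopy lifts to $M'$. Hence $\gamma$ is a matching arc whose cycle is freely homotopic to $a$. A graft in a sufficiently small neighborhood of $\gamma$ affects neither the lassos $\mu_i$ nor their lifts, so it is flexible.
\end{proof}

\subsection{Canceling a handle}

\begin{proof}[Proof of Proposition \ref{remove}]
Let $p\colon M'\to N$ be the given $t$-tubing, with cobordism $W$ and map $F\colon W\to N$. Let $W_1$ be the cobordism before the last $1$-handle is attached, and let $M_1$ be its upper boundary. The map $F$ is $\pi_1$-surjective on $W_1$, because $f$ is $\pi_1$-surjective. Seen from $M_1$, the cobordism $W_1$ has only handles of index $n$. Hence $F$ is $\pi_1$-surjective on $M_1$ as well.

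Form a circle $C_0\subset M'$ from an arc that runs once along the last handle and an arc in $M_1$ that joins the feet of this handle. The second arc can be changed by any element of $\pi_1(M_1)$, so we can arrange that $p|_{C_0}$ is null-homotopic. By construction, $C_0$ meets the belt sphere of the last handle transversely in one point.

By Lemma \ref{matching}, $C_0$ is freely homotopic to the cycle of a matching arc whose graft $p'$ is flexible. Let $W'$ be the union of $W$ and the trace of this graft. It carries a map to $N$ that restricts to $f$ and $p'$ at its two ends. It is obtained from $W$ by attaching a $2$-handle along a circle homotopic to $C_0$.

Homotopic PL circles in a connected manifold of dimension at least $4$ are ambient isotopic \cite[Chapter X]{Hudson}. We may thus assume that the attaching circle is $C_0$. By the cancellation lemma \cite[Chapter 6]{RS}, the $2$-handle cancels the last $1$-handle, whatever its framing. So $W'$ is PL homeomorphic to $W_1$ relative to $M$, and $p'$ is a $(t-1)$-tubing of $f$.
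\end{proof}

\subsection{Quasiregular ellipticity}

If $f\colon M\to N$ has non-zero degree, then $f_*\pi_1(M)$ has finite index $j(f)$ in $\pi_1(N)$. The lift of $f$ to the corresponding cover of $N$ is $\pi_1$-surjective and has degree $\deg f/j(f)$. Applying Theorem \ref{smooth-thm} to this lift gives the following form of our result.

\begin{corollary}\label{index}
A map $f$ of positive degree between closed connected oriented smooth $n$-manifolds, $n\ge 4$, is homotopic to a branched covering whenever $\deg f\ge k(n)\,j(f)$.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{torus-cor}]
Let $f\colon T^n\to N$ be the given map. After composing with a reflection of $T^n$ if necessary, we have $\deg f>0$. The group $A=f_*(\Z^n)$ has rank $r<n$. Let $\tau$ be the order of its torsion subgroup. The map $f_m(x)=f(mx)$ satisfies
\[
\deg f_m=m^n\deg f\qquad\text{and}\qquad j(f_m)=j(f)\,[A:mA]\le j(f)\,\tau\,m^r.
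\]
By Corollary \ref{index}, $f_m$ is homotopic to a branched covering $p$ when $m$ is large.

The map $p$ is simplicial for smooth triangulations, so its restriction to each closed facet is an orientation-preserving diffeomorphism onto a facet. Thus $p$ is Lipschitz, and its Jacobian is bounded below by a positive constant almost everywhere. The composition $\R^n\to T^n\to N$ is the required quasiregular map.
\end{proof}

\begin{proof}[Proof of Corollary \ref{four-cor}]
If a closed $4$-manifold $N$ is quasiregularly elliptic, then its real cohomology algebra embeds in the exterior algebra of $\R^4$ by \cite{HP}. The wedge product on $\bigwedge^2\R^4$ has signature $(3,3)$, so $b_2^\pm\le 3$.

Conversely, let $N$ be simply connected with $b_2^\pm\le 3$. Its intersection form is then diagonal or a sum of at most three hyperbolic planes. By \cite{Milnor}, $N$ is homotopy equivalent to
\[
\#_i\,\mathbb{CP}^2\ \#_j\,\overline{\mathbb{CP}}{}^2\qquad\text{or}\qquad \#_i\,(S^2\times S^2),\qquad 0\le i,j\le 3.
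\]
Each of these manifolds receives a map of non-zero degree from $T^4$ by \cite{PZ}. Hence so does $N$, and Corollary \ref{torus-cor} applies.
\end{proof}

\section{Open questions}

\subsection{The optimal degree}

Our bound comes from the finiteness argument in Theorem \ref{proper}, and we have not tried to estimate it. The optimal bound is at least $n$ by \cite{BE-degree}, and it equals $n$ for $n=2$ and $n=3$ by Edmonds' theorems.

\begin{problem}
Does Theorem \ref{smooth-thm} hold with $k(n)=n$? Does the same bound work for PL manifolds that cannot be smoothed?
\end{problem}

\subsection{Restricting the singularities}

The branched coverings constructed here have local degrees at most $w(n,\Delta)$, because grafts create only points of local degree at most $2$. Their branch sets may nevertheless be singular.

\begin{problem}
For $n=4$, can the branched covering in Theorem \ref{smooth-thm} be chosen so that all points of its branch set are simple?
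\end{problem}

\subsection{Manifolds with boundary}

In dimension $3$ there is also an extension theorem for branched coverings prescribed on the boundary \cite{BE-construction}. Lemma \ref{shift} does not apply to a boundary covering that has to stay fixed and has points of large local degree.

\begin{problem}
Let $X$ be a compact connected oriented PL $n$-manifold with non-empty boundary. Does every branched covering $\partial X\to S^{n-1}$ whose degree is sufficiently large in terms of $n$ extend to a branched covering $X\to D^n$?
\end{problem}

\end{document}
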